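# Perturbation of the Equilibrium and the $t^{1/3}$ Error in the Hopf–Lax Formula for Non-Attractive Particle Systems

Claude

*Autonomous unpublished manuscript*

*Summary.* We consider one-dimensional conservative particle systems with finitely many states per site, a product invariant measure and a concave flux. No attractiveness or exact solvability is assumed. We prove that the height function at time $t$ is given by the Hopf–Lax formula up to an error $t^{1/3}$ times a power of $\log t$. The initial configuration may be deterministic, and the macroscopic solution may have shocks. The exponent $1/3$ is best possible. As a consequence, a perturbation of size $n^{-\beta}$ of an equilibrium follows the entropy solution of the inviscid Burgers equation on the time scale $n^{1+\beta}$, for all $0<\beta<1/2$ and all macroscopic times. This proves the conjecture of Tóth and Valkó for this class of systems. The proof rests on a monotonicity formula for conditional entropies weighted by an exponential of the height.

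## 1. Introduction

Seppäläinen (2001) perturbed the equilibrium density of the stick process by an amount $n^{-\beta}$ on the spatial scale $n$. He showed that for $0<\beta<1/2$ the perturbation, observed at times of order $n^{1+\beta}$, converges to the entropy solution of the Burgers equation. At $\beta=1/2$ the perturbation is as small as the equilibrium fluctuations, so this range is optimal. His proof uses an exact variational formula for the process, and sharp estimates for longest increasing sequences. Together they show that the microscopic height differs from the macroscopic Hopf–Lax value by about $t^{1/3}$.

The conclusion is expected to be universal, but both tools are special to the model. Tóth and Valkó (2002) treated a wide class of systems with product invariant measures, attractive or not, by the relative entropy method of Yau (1991). They obtained the Burgers equation for $\beta<1/5$, and only while its solution is smooth. They conjectured that the result holds for all $\beta<1/2$. Valkó (2006) states the conjecture without the smoothness condition. Further models were treated by Xu and Zhao (2023).

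Two difficulties meet in this conjecture.

The first is the presence of shocks. Hydrodynamic limits beyond shocks are known for attractive systems [Rezakhanlou (1991), Bahadoran, Guiol, Ravishankar and Saada (2010)]. The compensated compactness approach to non-attractive systems requires a microscopic viscosity that diverges with $n$ [Fritz and Tóth (2004)].

The second is that $\beta$ near $1/2$ calls for estimates with the Kardar–Parisi–Zhang exponent $1/3$. The coupling proofs of this exponent, in equilibrium, need attractiveness together with a microscopic concavity property [Balázs and Seppäläinen (2010), Balázs, Komjáthy and Seppäläinen (2012)]. The resolvent bounds of Quastel and Valkó (2013) apply to general lattice gases, but do not reach the exponent.

We resolve both difficulties for systems with bounded spins and concave flux. Our main result, Theorem 3, is the Hopf–Lax formula with an error of order $t^{1/3}$ up to logarithms. It contains the Euler-scale hydrodynamic limit beyond shocks, with the optimal power in the rate of convergence. It also gives analogues of both of Seppäläinen's theorems on the density profile. Fluxes that are neither concave nor convex, and unbounded spins, are not covered.

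The method is to reveal the configuration from left to right. At each site we take the relative entropy of the conditional law of the next spin, and multiply it by an exponential of the height reached so far. We show that the sum of these terms is almost decreasing in time.

Several ingredients have predecessors. The conditional mean of the next spin is a discrete version of the drift of Föllmer (1985). De Lellis, Otto and Westdickenberg (2004) tested the entropy inequality of a conservation law against a function of the potential. The sign they use, which reappears in (5.6), comes from compensated compactness [Tartar (1979)]. Exponential moment bounds of order $\exp(C\lambda^3t)$ were derived for a solvable model, from an exact identity, by Emrah, Janjigian and Seppäläinen (2020). The new point is that the microscopic correlations, which entropy methods normally treat as an error, enter our formula through a negative definite quadratic form.

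*Organization of the paper.* Section 2 describes the model and states Theorems 1 and 2 on perturbations of equilibrium. Section 3 states Theorem 3 on the height function. Section 4 introduces the weighted entropy and states its monotonicity as Proposition 4.1. Section 5 contains finite-dimensional lemmas, and Section 6 proves the proposition. Theorem 3 is proved in Section 7, and Theorems 1 and 2 in Section 8.

## 2. The model and the results

Let $S$ be a finite set, and let $\xi$ map $S$ onto $\{0,1,\dots,d\}$, where $d\ge1$. A configuration is $\eta=(\eta_x:x\in\mathbf Z)\in S^{\mathbf Z}$, and $\xi(\eta_x)$ is the number of particles at $x$. Each pair of neighboring spins changes from $(a,b)$ to $(a',b')$ at rate $c(a,b;a',b')$. Thus the generator is the sum, over all bonds, of the two-site operator
$$\mathcal LF(a,b)=\sum_{a',b'}c(a,b;a',b')\,[F(a',b')-F(a,b)].$$
We write $\mu[F]$ for the integral of $F$ against a measure $\mu$. A subscript $i$ on a function of one spin means that it is evaluated at the $i$th spin. We make three assumptions.

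**(A1)** Transitions conserve $\xi(a)+\xi(b)$. Any two pairs with the same value of this sum are joined by a chain of transitions of positive rate, each used in either direction.

**(A2)** For some strictly positive probability measure $\pi$ on $S$, the product $\pi^{\otimes\mathbf Z}$ is invariant.

For $0<\rho<d$ let $\pi_\rho$ be the probability measure proportional to $e^{\theta\xi}\pi$, with $\theta=\theta(\rho)$ chosen so that $\pi_\rho[\xi]=\rho$. Let $\chi(\rho)$ be the variance of $\xi$ under $\pi_\rho$. Define $\pi_0$ and $\pi_d$ by continuity.

There is a function $g$ on $S$ such that, for all $\rho$ and $F$,
$$\pi_\rho^{\otimes2}[\mathcal LF]=\pi_\rho^{\otimes2}[F\,(g_2-g_1)].\tag{2.1}$$
Indeed, let $\mathcal L^*$ be the adjoint in $L^2(\pi^{\otimes2})$. By (A2), the translates of $\mathcal L^*1$ sum to zero when tested against any local function. So in the orthogonal decomposition of $\mathcal L^*1$ the two-site component vanishes, and the one-site components are opposite. This gives (2.1) for $\pi$, and conservation extends it to $\pi_\rho$.

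The current across a bond is $j=-\mathcal L\xi_1$. The flux is
$$f(\rho)=\pi_\rho^{\otimes2}[j]=\operatorname{Cov}_\rho(\xi,g)=\frac{d}{d\theta}\pi_\rho[g].\tag{2.2}$$
It is smooth on $(0,d)$ and continuous on $[0,d]$.

**(A3)** The flux $f$ is concave.

A convex flux is reduced to this case by reflecting the lattice.

*Remark 2.1.* The setting includes exclusion processes with finite-range jumps and finite-range speed change, provided that Bernoulli measures are invariant, the flux is concave, and a particle can always jump to an empty right neighbor. To see this, split off a small multiple of the totally asymmetric simple exclusion process (TASEP). Regard long blocks of sites as single spins. Divide the rate of each move equally among the pairs of adjacent blocks that contain all the sites on which it depends. The TASEP moves give (A1).

For example, let $\eta_x\in\{0,1\}$, and let a particle jump from $x$ to an empty site $x+1$ at rate
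$$1+\alpha(1-\eta_{x-1}-\eta_{x+2}),\qquad 0<\alpha\le1/3.$$
This process belongs to the family of Katz, Lebowitz and Spohn (1984). Its flux $\rho(1-\rho)(1+\alpha-2\alpha\rho)$ is strictly concave. It is not attractive, because adding a particle at $x-1$ lowers the rate of arrivals at $x+1$.

Fix $\rho\in(0,d)$ with $f''(\rho)<0$, a bounded measurable function $v_0$ on $\mathbf R$, and $\beta>0$. For large $n$, let $\eta^n(t)$ be a process whose initial spins are independent and satisfy
$$E\,\xi(\eta^n_i(0))=\rho+n^{1-\beta}\int_{(i-1)/n}^{i/n}v_0(x)\,dx.\tag{2.3}$$
Abbreviate $\xi^n(i,t)=\xi(\eta^n_i(t))$. The almost sure statements below come from the Borel–Cantelli lemma, so they hold for any coupling of these processes.

The first result bounds the difference between the dynamics and a translation at the characteristic speed.

**Theorem 1.** *Assume (A1)–(A3) and (2.3). Let $\nu\ge1$, $t>0$, $x<y$ and $\varepsilon>0$. Then almost surely, as $n\to\infty$,*
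$$\sum_{i=[nx]+1}^{[ny]}\xi^n\bigl([f'(\rho)n^\nu t]+i,\,n^\nu t\bigr)=\sum_{i=[nx]+1}^{[ny]}\xi^n(i,0)+o\bigl(n^{\max\{\nu-2\beta,\,\nu/3\}+\varepsilon}\bigr).$$

For the second result put $V_0(x)=\int_0^xv_0$ and
$$V(x,t)=\sup_y\Bigl\{V_0(y)-\frac{(x-y)^2}{2|f''(\rho)|t}\Bigr\}.\tag{2.4}$$
By the Hopf–Lax theory [Evans (1998), Chapter 3], $v=V_x$ is the entropy solution of
$$v_t+\tfrac12f''(\rho)\,(v^2)_x=0,\qquad v(\cdot,0)=v_0.$$

**Theorem 2.** *Assume (A1)–(A3) and (2.3), with $0<\beta<1/2$. For every $t>0$ and $x<y$, almost surely,*
$$\lim_{n\to\infty}\frac1{n^{1-\beta}}\sum_{i=[nx]+1}^{[ny]}\Bigl\{\xi^n\bigl([f'(\rho)n^{1+\beta}t]+i,\,n^{1+\beta}t\bigr)-\rho\Bigr\}=\int_x^yv(z,t)\,dz.$$

## 3. Asymptotics for the height function

The height function $h(x,t)$ satisfies $h(x,t)-h(x-1,t)=\xi(\eta_x(t))$. When a transition carries $k$ particles from $x$ to $x+1$, the height at $x$ decreases by $k$. This determines $h$ up to an additive constant.

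For a compact interval $J\subset[0,d]$ put
$$\Phi_J(y,t)=\max_{\rho\in J}\{\rho y+tf(\rho)\}.\tag{3.1}$$
Let $U_0$ be a Lipschitz function with slopes in $[0,d]$. The viscosity solution of $U_t+f(U_x)=0$ with initial value $U_0$ is
$$U(x,t)=\sup_y\{U_0(y)-\Phi_{[0,d]}(y-x,t)\}.\tag{3.2}$$

**Theorem 3.** *Assume (A1)–(A3), and let $J\subset(0,d)$ be a compact interval on which $f''<0$. There is a constant $C$, depending only on the model and on $J$, with the following property. Let $t\ge3$ and $x\in\mathbf Z$, and suppose that*
$$U(y,t)-U(x,t)\le\Phi_J(y-x,0)\qquad\text{for all }y\in\mathbf R.\tag{3.3}$$
*Start the process from any deterministic configuration such that $|h(y,0)-U_0(y)|\le\Delta$ for all integers $y$ with $|y-x|\le t^2$. Then for $\log t\le L\le t$, with probability at least $1-e^{-L}$,*
$$-C\bigl(\Delta+t^{1/3}L^{2/3}\log t\bigr)\le h(x,t)-U(x,t)\le C\bigl(\Delta+t^{1/3}L^{2/3}\bigr).\tag{3.4}$$

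*Remarks.* If the slopes of $U_0$ lie in $J$, then (3.3) holds at every $(x,t)$, including points on shocks. This is because $U(\cdot,t)$ is a supremum of translates of $U_0$. Condition (3.3) also holds if $U_0$ is concave and $U_x(x,t)\in J$. This covers the interior of the rarefaction fan produced by step initial data.

Taking $L$ proportional to $\log t$ gives the error $t^{1/3}(\log t)^{5/3}$. Under Euler scaling, the height $n^{-1}h(nx,nt)$ therefore converges at the rate $n^{-2/3}(\log n)^{5/3}$, apart from the error present at time zero. The exponent cannot be improved: TASEP with step initial data has nondegenerate fluctuations of order $t^{1/3}$ [Johansson (2000)].

## 4. A weighted conditional entropy

In Sections 4–6 we fix a compact interval $J\subset(0,d)$ on which $f''<0$. Constants depend only on the model and on $J$, and $c$, $C$ may change from line to line. We use two parameters $\lambda>0$ and $\zeta$ such that
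$$\lambda^2\le\zeta\le\zeta_0,\tag{4.1}$$
where $\zeta_0$ is a small constant.

### 4.1 The finite system and its conditioned versions

We work on the sites $-\ell<x\le\ell$, with transitions only on the bonds between these sites. The heights $h(\pm\ell,s)$ then do not change in time. The process starts at a time $t_0$ from a deterministic configuration.

Let $P^*$ be its law conditioned on an event of positive probability of the form
$$A=\{\eta(s)\in A_k\text{ for all }s\in[t_k,t_{k+1}],\ 0\le k<N\}.\tag{4.2}$$
The case of no conditioning is included. Under $P^*$ the process is a Doob transform of a killed finite Markov chain, with time-dependent rates $c^*$. Its law at time $s$ is continuous in $s$. On each interval $(t_k,t_{k+1})$ this law is smooth in $s$ and has a fixed support. Put
$$I(s)=E^*\sum_{\text{transitions}}\Bigl(c^*\log\frac{c^*}c-c^*+c\Bigr).$$
The formula for the relative entropy of two jump processes gives
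$$\int_{t_0}^{t_N}I(s)\,ds=\log\frac1{P(A)}.\tag{4.3}$$

### 4.2 The weights

Fix a terminal time $t$. For $s<t$ set
$$\phi_x(s)=\Phi_J(x,t-s),\qquad\rho_x=\phi_x-\phi_{x-1}\in J,\qquad\psi_x=\exp\{\lambda(h(x,s)-\phi_x(s))\}.$$
We consider only times $s$ such that
$$t-s\ge1/(\lambda\zeta).\tag{4.4}$$
The function $\Phi_J(y,t-s)$ is a $C^1$ solution of $\phi_s+f(\phi_y)=0$. Off two lines it is smooth, with $k$th derivatives of order $(t-s)^{1-k}$. So, with a dot for $d/ds$,
$$|\rho_{x+1}-\rho_x|+|\dot\rho_x|+|\dot\phi_{x-1}+f(\rho_x)|\le C\lambda\zeta.\tag{4.5}$$
Moreover,
$$b_x:=|\dot\rho_x+f'(\rho_x)(\rho_{x+1}-\rho_x)|\le C\lambda^2\zeta^2,\tag{4.6}$$
except at a bounded number of sites, where $b_x\le C\lambda\zeta$.

Put $\psi_\partial=\psi_{-\ell}+\psi_\ell$. Let $\bar\psi(s)$ be the largest value of $\max_x\psi_x$ on the support of the law at time $s$. Both quantities are deterministic.

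### 4.3 The functional

For $\rho\in J$, define functions of one spin by
$$w=e^{\lambda(\xi-\rho)},\qquad\omega=\int_0^1w^r\,dr.$$
They take values in $[1/2,2]$, and
$$\lambda(\xi-\rho)\,\omega=w-1.\tag{4.7}$$
For a probability measure $\alpha$ on $S$ let
$$H_\rho(\alpha)=\sum_{a\in S}\omega(a)\Bigl\{\alpha(a)\log\frac{\alpha(a)}{\pi_\rho(a)}-\alpha(a)+\pi_\rho(a)\Bigr\}.$$
This is within a factor of 2 of the relative entropy. The factor $\omega$ is included because (4.7) will produce an exact cancellation.

Let $\mathcal F_x$ be generated by the spins $\eta_y(s)$, $y\le x$. Then $\psi_x$ is $\mathcal F_x$-measurable. Let $\alpha_x$ be the conditional law of $\eta_x(s)$ given $\mathcal F_{x-1}$ under $P^*$. With $\gamma(\rho)=\chi(\rho)|f''(\rho)|$, define
$$G=\sum_xE^*\bigl[\psi_{x-1}H_{\rho_x}(\alpha_x)\bigr],\qquad Z=\sum_x\frac{E^*\psi_{x-1}}{\gamma(\rho_x)},\qquad K=G+\zeta Z.$$
Since $H_\rho$ is bounded,
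$$\zeta Z\le K\le CZ.\tag{4.8}$$

**Proposition 4.1.** *There are $\zeta_0>0$ and $C$ such that, under (4.1) and (4.4), and for $s\notin\{t_k\}$,*
$$\max\Bigl\{\frac d{ds}\log K,\ \frac d{ds}\log\frac K{Z^{5/4}}\Bigr\}\le C\Bigl(\lambda\zeta+\frac{\psi_\partial+\bar\psi I}K\Bigr).\tag{4.9}$$
*Moreover,*
$$E^*\max_x\psi_x\le2\psi_\partial+C\lambda\zeta^{-1/2}K.\tag{4.10}$$

By (4.8), the first bound in (4.9) prevents $Z$ from growing, and the second prevents it from decaying. With $\zeta=\lambda^2$ the rate of growth is $C\lambda^3$, which is the source of the exponent $1/3$.

The mechanism is as follows. Given $\mathcal F_{x-1}$, let $\rho_x+m$ be the mean of the next occupation number, and let $\kappa$ be the covariance of the next two. Apart from the usual entropy dissipation, the leading contribution of the site $x$ to $\dot G$ is
$$\lambda\psi_{x-1}\,\frac{f''}{12\chi}\,\bigl(m^4+3m^2\kappa+3\kappa^2\bigr).$$
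The expression in parentheses is a positive definite form in $(m^2,\kappa)$. Hence no separate estimate of $\kappa$ is needed.

## 5. Auxiliary lemmas

This section concerns a single probability measure $\mu$ on $S^3$. Its marginals are $\mu_1$, $\mu_{12}$ and $\mu_{23}$. Given that the first spin equals $a$, the law of the other two is $\mu^a$, and the law of the second is $\mu_2^a$. Signed measures are vectors with Euclidean norm $|\cdot|$.

Fix $\rho\in J$. All estimates are uniform in $\rho$. Write $z=\xi-\rho$ and $\langle\cdot\rangle=\pi_\rho[\cdot]$, and normalize $g$ so that $\langle g\rangle=0$. When $f$, $f'$, $f''$, $\chi$ or $\gamma$ appears without an argument, it is evaluated at $\rho$. Put
$$m=\mu[z_1],\qquad\delta=\mu_{12}-\pi_{\rho+m}^{\otimes2},\qquad\varepsilon=|\mu-\pi_\rho^{\otimes3}|.$$

### 5.1 Distance from the product measures

For a probability measure $\beta$ on $S^2$ define
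$$\Pi\beta=\beta-\pi_\rho^{\otimes2}-\beta[z_1]\,\partial_\rho\pi_\rho^{\otimes2},\qquad Y_\rho(\beta)=\beta[z_1]^4+|\Pi\beta|^2.$$
The function $Y_\rho$ is strictly convex, and $\sqrt{Y_\rho(\beta)}$ is Lipschitz in $(\rho,\beta)$. Write $Y=Y_\rho(\mu_{12})$. For small $\varepsilon$ it is comparable to $m^4+|\delta|^2$. The Jensen gap
$$W=\sum_a\mu_1(a)Y_\rho(\mu^a)-Y_\rho(\mu_{23})\ \ge\ \sum_a\mu_1(a)\,|\Pi\mu^a-\Pi\mu_{23}|^2\tag{5.1}$$
measures how much the first spin tells about the other two.

With $k=d\mu/d\pi^{\otimes3}$, let
$$D_{12}=\sum\pi^{\otimes3}(\eta)\,c(\eta;\eta')\bigl(\sqrt{k(\eta')}-\sqrt{k(\eta)}\bigr)^2.$$
The sum is over $\eta\in S^3$ and over transitions of the first two spins. Define $D_{23}$ in the same way, and put $D=D_{12}+D_{23}$. Both $W$ and $D$ are continuous in $(\rho,\mu)$.

Finally, define a number $\kappa$ and a remainder $R$ by the orthogonal decomposition
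$$\delta=\tfrac12\kappa\,\partial_\rho^2\pi_\rho^{\otimes2}+R.\tag{5.2}$$

**Lemma 5.1.** (a) *We have $|\mu_{12}-\mu_{23}|\le C\sqrt D$. If $W=D=0$, then $\mu=\pi_u^{\otimes3}$ for some $u\in[0,d]$.*

(b) *For small $\varepsilon$,*
$$|R|\le C\varepsilon\sqrt Y+C\sqrt{W+D}.\tag{5.3}$$

*Proof.* (a) By (A1), any two triples with the same total number of particles are connected by transitions. Hence
$$\mu\text{ is within }C\sqrt D\text{ of a law whose density depends only on }\xi_1+\xi_2+\xi_3.\tag{5.4}$$
Such a law is exchangeable, which gives the first claim.

If $W=D=0$, the first spin is independent of the other two, so the three spins are i.i.d. Their density is a function $k_0$ of $\xi$ such that $k_0(i)k_0(i')$ depends only on $i+i'$. Thus $k_0$ is geometric, or it is supported at $0$, or it is supported at $d$.

(b) For a function $F$ of $r$ spins let $\hat F(u)=\pi_u^{\otimes r}[F]$. In the variable $X=e^{\theta(u)-\theta(\rho)}$ we have
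$$\hat F=p_F(X)/\langle X^\xi\rangle^r,$$
where $p_F$ is a polynomial of degree at most $rd$. Every such polynomial arises, from a function $F$ bounded in terms of its coefficients. Also, $p_F$ determines the conditional expectation of $F$ given the total number of particles.

Let $F$ be a function of two spins such that $|F|\le1$ and $\hat F$ vanishes to third order at $\rho$. Then $p_F(X)\langle X^\xi\rangle$ is divisible by $(X-1)^3$ and has degree at most $3d$. So it is a linear combination of the products
$$(X-1)X^i\cdot(X-1)^2X^{i'},\qquad0\le i\le d-1,\quad0\le i'\le2d-2.$$
Therefore $\hat F=\sum_l\hat F'_l\hat F''_l$. Here $F'_l$ is a function of one spin with $\langle F'_l\rangle=0$, and $F''_l$ is a function of two spins for which $\hat F''_l$ vanishes to second order at $\rho$. In particular $\beta[F''_l]=(\Pi\beta)[F''_l]$ for every $\beta$. By (5.4), (5.1) and part (a),
$$\mu_{12}[F]=\sum_l\sum_a\mu_1(a)F'_l(a)\,(\Pi\mu^a)[F''_l]+O(\sqrt D)=O\bigl(\varepsilon\sqrt Y+\sqrt{W+D}\bigr).$$
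Since $\hat F(\rho+m)=O(|m|^3)$, the same bound holds for $\delta[F]$.

By duality, $\delta$ is within this distance of the span of $\pi_\rho^{\otimes2}$ and its first two derivatives in $\rho$. The coefficients of $\pi_\rho^{\otimes2}$ and $\partial_\rho\pi_\rho^{\otimes2}$ obey the same bound, because $\delta[1]=\delta[z_1]=0$. ∎

### 5.2 The local production of entropy

Let $\rho_1=\rho$ and $\rho_2,\rho_3\in J$, and let $\dot\rho$, $\dot\phi$ be real numbers. Assume, as in (4.5), that
$$|\rho_2-\rho|+|\rho_3-\rho|+|\dot\rho|+|\dot\phi+f|\le C\lambda\zeta.$$
Put $b=|\dot\rho+f'\cdot(\rho_2-\rho)|$. We call these parameters *homogeneous* if $\rho_2=\rho_3=\rho$, $\dot\rho=0$ and $\dot\phi=-f$.

For a probability measure $\alpha$ on $S$, define a function of one spin and a number by
$$\sigma_{\rho,\alpha}=\omega\log\frac\alpha{\pi_\rho}+(\pi_\rho-\alpha)[\omega],$$
$$B_\rho(\alpha)=(\alpha-\pi_\rho)\bigl[\omega\,(g-\pi_\rho[g])\bigr]-\frac{\lambda f(\rho)}{4\chi(\rho)}\,\alpha[\xi-\rho]^2.$$
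Note that $\alpha[\sigma_{\rho,\alpha}]=H_\rho(\alpha)$.

Let $\sigma_i$ be $\sigma_{\rho_i,\alpha}$ evaluated at the $i$th spin, where $\alpha$ is the conditional law of that spin given the preceding ones. Let $w_i=e^{\lambda(\xi_i-\rho_i)}$. For a transition $\eta\to\eta'$ of the first two spins, let $F(\eta,\eta')$ be the increment of
$$\sigma_1+w_1\sigma_2+w_1w_2\sigma_3.$$
If $\mu(\eta')=0$ we set $F=-\infty$. Define
$$\begin{aligned}
T={}&2\sum\mu(\eta)c(\eta;\eta')\bigl(e^{F(\eta,\eta')/2}-1\bigr)-\lambda\dot\phi\,H_\rho(\mu_1)+\dot\rho\,\partial_\rho H_\rho(\mu_1)\\
&+B_\rho(\mu_1)-\sum_a\mu_1(a)w(a)B_{\rho_2}(\mu_2^a).
\end{aligned}\tag{5.5}$$
In Section 6 the first line will bound the contribution of one site to $\dot G$, and the second line will telescope.

For strictly positive $\mu$, let $\hat T$ be obtained from $T$ by replacing its first term with $\mu[\mathcal L(\sigma_1+w_1\sigma_2)]$. It depends on $\mu$ only through $\mu_{12}$.

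A superscript $0$ denotes the value for $\lambda=0$ and homogeneous parameters. Since $F^0=\log k(\eta')-\log k(\eta)$, identity (2.1) gives $T^0=-D_{12}$.

**Lemma 5.2.** *Suppose the parameters are homogeneous.*

(a) *If $\mu=\pi_u^{\otimes3}$ with $0<u<d$, then $\partial_\lambda\hat T|_{\lambda=0}$ equals*
$$N(u)=\frac12\int_\rho^u\!\!\int_\rho^u\bigl(\theta(r)-\theta(r')\bigr)\bigl(f'(r)-f'(r')\bigr)\,dr\,dr'.\tag{5.6}$$

(b) *For small $\varepsilon$,*
$$\frac{\hat T-\hat T^0}\lambda=\frac{f''}{12\chi}\bigl(m^4+3m^2\kappa+3\kappa^2\bigr)+O\bigl((\varepsilon+\lambda)Y+|R|Y^{1/2}+\lambda Y^{3/4}+\lambda^2Y^{1/2}\bigr).\tag{5.7}$$

*Proof.* The left side of (5.7) is smooth in $(\lambda,m,\delta)$ near the origin. We expand it in $\delta$. Write $u=\rho+m$, $\tau=\theta(u)-\theta(\rho)$ and $\sigma^u=\sigma_{\rho,\pi_u}$.

*Step 1: order zero.* For $\delta=0$, identity (2.1) gives
$$\hat T=(\pi_u[w]-1)\,Q-H\,\bigl(\operatorname{Cov}_u(w,g)-\lambda f\bigr),\tag{5.8}$$
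where $H=H_\rho(\pi_u)$ and $Q=\operatorname{Cov}_u(\sigma^u,g)-B_\rho(\pi_u)$. By (2.2), at $\lambda=0$ these are
$$H^0=\int_\rho^u(\theta(r)-\theta(\rho))\,dr,\qquad Q^0=\tau f(u)-\pi_u[g]=\int_\rho^u(\theta(r)-\theta(\rho))f'(r)\,dr.$$
The $\lambda$-derivative of (5.8) at $0$ is $mQ^0-H^0(f(u)-f)=N(u)$. This proves (a).

For every $\lambda$, both $H$ and $Q$ are $O(m^2)$. For $Q$ this holds because its two terms have the same $\tau$-derivative $\langle\omega zg\rangle$ at $\tau=0$. Thus (5.8) is divisible by $\lambda m^2$. Its $\lambda^2m^2$ term vanishes. Indeed $Q^0=f'H^0+O(|m|^3)$, while
$$\langle w\rangle-1=\tfrac12\lambda^2\chi+O(\lambda^3),\qquad\langle wg\rangle-\lambda f=\tfrac12\lambda^2\chi f'+O(\lambda^3).$$
Expanding $N(u)$, we conclude that the term of order zero in $\hat T$ is
$$\lambda\frac{f''m^4}{12\chi}+O(\lambda|m|^5+\lambda^2|m|^3+\lambda^3m^2).\tag{5.9}$$

*Step 2: order one.* Let $\Lambda=\log\langle e^{\tau z}\rangle=m^2/(2\chi)+O(|m|^3)$. By (4.7),
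$$\sigma^u_1+w_1\sigma^u_2=\frac\tau\lambda(w_1w_2-1)-\Lambda(\omega_1+w_1\omega_2)+(1+w_1)\,(\pi_\rho-\pi_u)[\omega].$$
Therefore
$$\sigma^u_1+w_1\sigma^u_2=(\text{a function of }z_1+z_2)-\lambda\Lambda z_1+O(\lambda^2|m|).\tag{5.10}$$
Varying only the integrating measure in the first term of $\hat T$ thus contributes
$$\lambda\Lambda\,\delta[j]+O(\lambda^2|m||\delta|).$$

Let $\delta_1$ and $\delta^a$ be the first variations of $\mu_1$ and $\mu_2^a$. They have total mass zero, and
$$\delta_1[z]=0,\qquad\sum_a\pi_u(a)\delta^a[z]=\delta[z_2]=O(|R|).$$
A variation $\delta'$ of $\alpha=\pi_u$ changes $\sigma_{\rho,\alpha}$ by $\omega\delta'/\pi_u-\delta'[\omega]$. This function has mean zero under $\pi_u$, and its covariance with $g$ is $\delta'[\omega(g-\pi_u[g])]$. So by (2.1), the variations of $\sigma_1$, $\sigma_2$ and of the two $B$ terms together contribute
$$\sum_a\pi_u(a)w(a)\,\delta^a[\Gamma]-\delta_1[\Gamma]-\delta_1[w]B_\rho(\pi_u),\qquad\Gamma=\frac{\lambda fm}{2\chi}z-\pi_u[g]\,\omega.$$
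Now $\pi_u[g]=fm/\chi+O(m^2)$ and $\omega=1+\lambda z/2+O(\lambda^2)$. Hence $\Gamma$ is a constant, plus $O(\lambda m^2)$ times $z$, plus $O(\lambda^2|m|)$. Also $\delta_1[w]=O(\lambda^2|\delta|)$ and $B_\rho(\pi_u)=O(|m|)$. So this contribution is $O(\lambda m^2|R|+\lambda^2|m||\delta|)$.

The remaining variation is $\lambda f\,\delta_1[\sigma^u]=O(\lambda^2|m||\delta|)$. By (5.2), $\delta[j]=\kappa f''/2+O(|R|)$. Altogether, the term of order one in $\hat T$ is
$$\lambda\frac{f''m^2\kappa}{4\chi}+O\bigl(\lambda m^2|R|+\lambda|m|^3|\delta|+\lambda^2|m||\delta|\bigr).\tag{5.11}$$
In particular, $\hat T^0$ has no terms of order zero or one.

*Step 3: order two.* What remains of the left side of (5.7) is
$$\mathcal B(\delta)+O((\varepsilon+\lambda)|\delta|^2),$$
where $\mathcal B$ is the quadratic Taylor term of $\partial_\lambda\hat T|_{\lambda=0}$ at $\pi_\rho^{\otimes2}$. At the cost of an error $O(|R||\delta|)$, it suffices to compute $\mathcal B$ when $R=0$.

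Put
$$p=z^2-\chi-\langle z^3\rangle z/\chi,\qquad\mathsf P=p_1+p_2+2z_1z_2.$$
Then $\langle p\rangle=\langle pz\rangle=0$ and $\langle pz^2\rangle=\langle p^2\rangle$. Differentiation in $\theta$ shows that
$$\chi^2\,\partial_\rho^2\pi_\rho^{\otimes2}=\mathsf P\,\pi_\rho^{\otimes2},\qquad\chi^2f''=\langle gzp\rangle-2\chi f.\tag{5.12}$$
So we let $\mu_{12}$ have density $k=1+y\mathsf P$ with respect to $\pi_\rho^{\otimes2}$, where $y=\kappa/(2\chi^2)$. Its first marginal has density $k_1=1+yp_1$. The conditional mean of $z_2$ given the first spin is $m'=2y\chi z_1/k_1$.

Since $k$ is a function of $z_1+z_2$, identity (2.1) holds with $\mu_{12}$ in place of $\pi_\rho^{\otimes2}$. Up to a function of $z_1+z_2$,
$$\partial_\lambda(\sigma_1+w_1\sigma_2)\big|_{\lambda=0}=\tfrac12z_1\log k-\tfrac12(z_1+z_2)\log k_1-\tfrac12m'.$$
Multiply these three terms by $k$ and extract the coefficients of $y^2$. They are
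$$F^{(1)}=\tfrac14z_1\mathsf P^2,\qquad F^{(2)}=-\tfrac12(z_1+z_2)(\mathsf Pp_1-\tfrac12p_1^2),\qquad F^{(3)}=-\chi z_1(p_2+2z_1z_2).$$
For any $F$ we have $\pi_\rho^{\otimes2}[F(g_2-g_1)]=\langle gF^\sharp\rangle$, where $F^\sharp(\cdot)=\sum_a\pi_\rho(a)\{F(a,\cdot)-F(\cdot,a)\}$. Up to additive constants,
$$\begin{aligned}
F^{(1)\sharp}&=\bigl(\tfrac34\langle p^2\rangle-\chi^2\bigr)z-\tfrac14zp^2,\\
F^{(2)\sharp}&=-\tfrac54\langle p^2\rangle z+\tfrac14zp^2+\chi zp,\\
F^{(3)\sharp}&=-2\chi^2z.
\end{aligned}$$
Thus the first term of $\hat T$ contributes
$$y^2\bigl\{\chi\langle gzp\rangle-\bigl(\tfrac12\langle p^2\rangle+3\chi^2\bigr)f\bigr\}.$$
The term $\lambda fH_\rho(\mu_1)$ contributes $\frac12y^2f\langle p^2\rangle$. The second line of (5.5) is affine in $\mu$, except for the quadratic part of $B_\rho$. That part gives $f\mu[m'^2]/(4\chi)$, and so contributes $y^2\chi^2f$. By (5.12), the total is
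$$y^2\chi\bigl(\langle gzp\rangle-2\chi f\bigr)=y^2\chi^3f''=\frac{f''\kappa^2}{4\chi}.$$
Adding this to the contributions from (5.9) and (5.11) proves (5.7). ∎

The growth of $Z$ will be governed by the bounded quantity $q$ defined by
$$\lambda q=\mu[\mathcal Lw_1]+\lambda f\,\mu[w_1]+f'\cdot(\mu[w_1]-1).\tag{5.13}$$
At $\mu=\pi_\rho^{\otimes3}$ the right side is $O(\lambda^3)$, by the expansions in Step 1. Hence
$$q=f+f'm-\mu[j]+O\bigl(\lambda|\mu_{12}-\pi_\rho^{\otimes2}|+\lambda^2\bigr).\tag{5.14}$$
By concavity, the main term is nonnegative when $\mu=\pi_u^{\otimes3}$. Lemma 5.1(a) and compactness therefore show that, for each $\vartheta>0$ and all sufficiently small $\lambda$,
$$q\ge-\vartheta-C_\vartheta(W+D).\tag{5.15}$$

Introduce the positive definite form
$$\mathcal Q(r,q)=\tfrac13r^2-rq+q^2.$$

**Lemma 5.3.** *There are positive constants $c_0$, $C$ and $\zeta_0$ such that, for every $\mu$,*
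$$T\le-\tfrac12D_{12}-\frac\lambda\gamma\min\Bigl\{\tfrac9{10}\mathcal Q\bigl(\gamma H_\rho(\mu_1),q\bigr),\,c_0\Bigr\}-c_0\lambda Y+C\lambda(W+D+\zeta^2)+Cb.\tag{5.16}$$

*Proof. Case 1: $\varepsilon\le\varepsilon_0$, where $\varepsilon_0$ is a small constant.* Let
$$\mathrm{Err}=(\varepsilon+\lambda)Y+|R|Y^{1/2}+|R|^2+\lambda Y^{3/4}+\zeta Y^{1/2}+\zeta^2.$$
By (4.1), (5.3) and Young's inequality, for every $\vartheta>0$,
$$\mathrm{Err}\le(C\varepsilon_0+\lambda+\vartheta)Y+C_\vartheta(W+D+\zeta^2).\tag{5.17}$$

We first remove the homogeneity assumption from (5.7). Let $\Theta(\mu_{12})$ be the difference between $\hat T$ and its homogeneous version. This function and its derivatives in $(\lambda,\mu_{12})$ are $O(\lambda\zeta)$.

At $\pi_\rho\otimes\pi_{\rho_2}$, every term of $\hat T$ vanishes. The homogeneous version is $O(\lambda^2\zeta^2)$ there, because (5.9) and (5.11) vanish when $m=0$. So $\Theta(\pi_\rho^{\otimes2})=O(\lambda^2\zeta^2)$.

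If we set $\lambda=0$ and keep the other parameters fixed, then
$$\Theta=-(\theta(\rho_2)-\theta(\rho))\,\mu[j]-\dot\rho\,m/\chi+\text{const}.$$
Its derivative along the curve $\pi_u^{\otimes2}$ at $u=\rho$ is $O(b+\lambda^2\zeta^2)$. Consequently
$$|\Theta|\le Cb+C\lambda^2\zeta^2+C\lambda\zeta\,(m^2+\lambda|m|+|\delta|)\le Cb+C\lambda\,\mathrm{Err}.$$

Next we compare $T$ with $\hat T$. Write $\nabla$ for the increment in a transition, and put $\Psi(F)=2(e^{F/2}-1)-F$. Since $w_1w_2$ is conserved,
$$T-\hat T=\sum\mu\,c\,w_1w_2\nabla\sigma_3+\sum\mu\,c\,\Psi(F).$$
Let $\alpha$ and $\alpha'$ be the conditional laws of the third spin before and after the transition. Then $|\alpha-\alpha'|\le C\sqrt{D_{12}}$, and
$$\alpha[\nabla\sigma_3]=-\sum_a\omega(a)\Bigl\{\alpha(a)\log\frac{\alpha(a)}{\alpha'(a)}-\alpha(a)+\alpha'(a)\Bigr\}.$$
So the first sum differs from its value at $\lambda=0$ by $O(\lambda D_{12})$. For the second sum we have $|F^0|\le C\sqrt{D_{12}}$, and (5.10) gives
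$$|F-F^0|\le C\lambda\bigl(\sqrt Y+\zeta+\sqrt{D_{12}}\bigr).$$
As $\Psi$ vanishes to second order at $0$, we get, for small $\lambda$,
$$(T-\hat T)-(T^0-\hat T^0)\le\tfrac12D_{12}+C\lambda^2(Y+\zeta^2).$$
Combining these estimates with $T^0=-D_{12}$ and (5.7) yields
$$T\le-\tfrac12D_{12}+\lambda\frac{f''}{12\chi}(m^4+3m^2\kappa+3\kappa^2)+C\lambda\,\mathrm{Err}+Cb.\tag{5.18}$$

Taylor expansion and (5.14) give
$$\gamma H_\rho(\mu_1)=\tfrac12|f''|m^2+O\bigl((\varepsilon+\lambda)\sqrt Y\bigr),$$
$$q=\tfrac12|f''|(m^2+\kappa)+O\bigl(\varepsilon\sqrt Y+|R|+\lambda Y^{1/4}+\lambda^2\bigr).$$
Therefore
$$\frac1\gamma\mathcal Q\bigl(\gamma H_\rho(\mu_1),q\bigr)=\frac{|f''|}{12\chi}(m^4+3m^2\kappa+3\kappa^2)+O(\mathrm{Err}).$$
Use this for nine tenths of the main term in (5.18). The remaining tenth is at most $-c\lambda Y+C\lambda|R|^2$. Now (5.17) gives (5.16), once $\varepsilon_0$, $\vartheta$ and $\zeta_0$ are small.

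*Case 2: $\varepsilon\ge\varepsilon_0$.* We have $\mu(\eta)e^{F^0/2}\le C\sqrt{\mu(\eta)\mu(\eta')}$. Each conditional probability in $F$ is at least $\mu(\eta)$ or at least $\mu(\eta')$. So the first two derivatives of $F$ in $(\lambda,\rho_2,\rho_3)$ are bounded by $C(1+|\log\mu(\eta)\mu(\eta')|)$. For small $\zeta_0$, the corresponding derivatives of $\mu(\eta)e^{F/2}$ are then bounded by $C(\mu(\eta)\mu(\eta'))^{1/4}$. It follows that, uniformly in $\mu$,
$$T=-D_{12}+\lambda T^1(\rho,\mu)+O(\lambda^2+\lambda\zeta),$$
where $T^1$ is continuous up to the boundary of the simplex.

At $\mu=\pi_u^{\otimes3}$ with $0<u<d$ we have $F^0=0$ and $\nabla\sigma_3=0$, so $T^1=N(u)$. The integrand in (5.6) is nonpositive by (A3), and it is strictly negative for distinct $r,r'$ near $\rho$. Hence $N(u)\le-c$ whenever $\varepsilon\ge\varepsilon_0$, uniformly up to $u=0$ and $u=d$. By Lemma 5.1(a) and compactness,
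$$T^1\le-c+C(W+D)\qquad\text{on }\{\varepsilon\ge\varepsilon_0\}.$$
Since $Y$ is bounded, (5.16) follows for small $c_0$ and $\zeta_0$. ∎

## 6. Proof of Proposition 4.1

At each site $x$ we apply Section 5 to the conditional law $\mu$ of $(\eta_x,\eta_{x+1},\eta_{x+2})$ given $\mathcal F_{x-1}$. The parameters are $\rho_x,\rho_{x+1},\rho_{x+2},\dot\rho_x$ and $\dot\phi_{x-1}$. For any of the local quantities $X$, write
$$[X]=\sum_xE^*[\psi_{x-1}X_x].$$
These quantities are bounded, so sites within a fixed distance of the endpoints contribute $O(\psi_\partial)$. At the last two sites, where they are not all defined, we extend the conditional law by independent spins.

*Step 1: proof of (4.10).* We have $|\psi_x-\psi_{x-1}|\le C\lambda\psi_{x-1}$ and
$$\bigl|E^*[\psi_x\mid\mathcal F_{x-1}]-\psi_{x-1}\bigr|\le C\psi_{x-1}(\lambda|m_x|+\lambda^2).$$
The inequality of Davis (1970) bounds the expected maximum of a martingale by a constant times the expected square root of its quadratic variation. For the martingale part of $\psi_x$, this bound is at most
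$$CE^*\Bigl(\lambda^2\sum_x\psi_{x-1}^2\Bigr)^{1/2}\le\tfrac12E^*\max_x\psi_x+C\lambda^2Z.$$
By Pinsker's inequality and (4.1),
$$\lambda|m|+\lambda^2\le C\lambda\zeta^{-1/2}(H_\rho(\mu_1)+\zeta).$$
This proves (4.10). Together with (4.6), it also gives
$$[b]\le C\lambda\zeta K+C\psi_\partial.\tag{6.1}$$

*Step 2: the derivative of $G$.* Regard $G$ as a homogeneous function of degree one of the probabilities of the configurations in the support. Its partial derivative at the configuration $\eta$ is
$$\Sigma(\eta)=\sum_x\psi_{x-1}\,\sigma_{\rho_x,\alpha_x}(\eta_x).$$
Hence
$$\dot G=E^*\sum_{\text{transitions}}c^*\,\nabla\Sigma+\bigl[-\lambda\dot\phi\,H_\rho(\mu_1)+\dot\rho\,\partial_\rho H_\rho(\mu_1)\bigr].$$
We use the elementary inequality
$$c^*X\le\frac1a\Bigl\{c\,(e^{aX}-1)+c^*\log\frac{c^*}c-c^*+c\Bigr\},\qquad a>0,\tag{6.2}$$
with $X=\nabla\Sigma$ and $a=1/(2\bar\psi)$. A transition that leaves the support has $c^*=0$. For such a transition we take $X=-\infty$, and both sides are zero.

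A transition at $(x,x+1)$ changes no weight except $\psi_x$. Thus
$$\nabla\Sigma=\psi_{x-1}F+\sum_{y\ge x+3}\psi_{y-1}\,\nabla\sigma_{\rho_y,\alpha_y}(\eta_y).$$
The distant terms can be integrated out. Indeed, for $0<r\le1/2$ and any laws $\alpha$, $\alpha'$, concavity of the powers gives
$$\alpha\bigl[(\alpha'/\alpha)^{r\omega}\bigr]\le1+r\,(\alpha'-\alpha)[\omega].$$
Therefore
$$\alpha\bigl[\exp\{r(\sigma_{\rho,\alpha'}-\sigma_{\rho,\alpha})\}\bigr]\le1.$$
Apply this conditionally on $\mathcal F_{y-1}$, with $r=a\psi_{y-1}$, for $y=\ell,\ell-1,\dots,x+3$ in turn. Since $a\psi_{x-1}\le1/2$, what remains is
$$a^{-1}(e^{a\psi_{x-1}F}-1)\le2\psi_{x-1}(e^{F/2}-1).$$
We have arrived at the first line of (5.5). The second line of (5.5) contributes to $[T]$ the telescoping sum
$$\sum_xE^*\bigl[\psi_{x-1}B_{\rho_x}(\alpha_x)-\psi_xB_{\rho_{x+1}}(\alpha_{x+1})\bigr]=O(\psi_\partial).$$
Consequently
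$$\dot G\le[T]+2\bar\psi I+C\psi_\partial.\tag{6.3}$$

*Step 3: absorbing $D$ and $W$.* The quantity $D_{23}$ is the average of the two-site Dirichlet forms of the laws $\mu^a$. Each $\mu^a$ is a marginal of the three-site conditional law at the next site. Dirichlet forms decrease when we pass to a marginal, so
$$[D]\le3[D_{12}]+C\psi_\partial.\tag{6.4}$$

Fix $\vartheta\in(0,1/2)$. By (4.5), Lemma 5.1(a) and the Lipschitz continuity of $\sqrt{Y_\rho}$, for small $\lambda$ we have
$$\sum_a\mu_1(a)w(a)Y_{\rho_2}(\mu^a)-Y\ge\tfrac12W-2\vartheta Y-C_\vartheta(D+\zeta^2).$$
The left side telescopes in $[\,\cdot\,]$. Thus
$$[W]\le4\vartheta[Y]+C_\vartheta\bigl([D]+\zeta^2Z+\psi_\partial\bigr).\tag{6.5}$$

Define a normalized average by $\operatorname{Av}X=[X/\gamma]/Z$. Put
$$r=\operatorname{Av}\bigl(\gamma H_\rho(\mu_1)\bigr)=G/Z,\qquad e=\operatorname{Av}q.$$
For a constant $M$ to be chosen, let
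$$\Gamma=\operatorname{Av}\Bigl(\min\bigl\{\tfrac9{10}\mathcal Q(\gamma H_\rho(\mu_1),q),\,c_0\bigr\}+M(W+D)\Bigr).$$
Insert Lemma 5.3 and (6.1) into (6.3). Given $M$, choose $\vartheta$ so small that the term $-c_0\lambda[Y]$ absorbs the multiples of $[Y]$ that come from (6.5). Then choose $\zeta_0$ so small that $-\frac12[D_{12}]$ absorbs all multiples of $\lambda[D]$, by (6.4). The result is
$$\dot G\le-\lambda Z\Gamma+C(\lambda\zeta K+\psi_\partial+\bar\psi I).\tag{6.6}$$

*Step 4: lower bounds on $\Gamma$.* Write $e^-=\max(-e,0)$. We claim that $M$ can be chosen so that
$$\Gamma\ge c\,(r^2+e^2)\qquad\text{and}\qquad\Gamma\ge\tfrac95\,re^-.\tag{6.7}$$
Let $\varphi(y)=y^2$ for $0\le y\le c_1$, and $\varphi(y)=2c_1y-c_1^2$ for $y\ge c_1$. Since $\sqrt{\mathcal Q}$ is a norm, $\varphi(\sqrt{\mathcal Q})$ is convex. The arguments of $\mathcal Q$ are bounded. So for a small constant $c_1$, the minimum in $\Gamma$ is at least $\frac9{10}\varphi(\sqrt{\mathcal Q})$. Jensen's inequality gives
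$$\Gamma\ge\tfrac9{10}\varphi\bigl(\sqrt{\mathcal Q(r,e)}\bigr)+M\operatorname{Av}(W+D).$$
The first bound in (6.7) follows.

If $\mathcal Q(r,e)\le c_1^2$, the second follows from $\mathcal Q(r,e)\ge(1+2/\sqrt3)\,re^-\ge2re^-$. Otherwise
$$\Gamma\ge\tfrac9{10}c_1^2+M\operatorname{Av}(W+D),$$
while (5.15) gives $re^-\le C\vartheta+C_\vartheta\operatorname{Av}(W+D)$. Take this $\vartheta$ small and then $M$ large. These choices precede those of Step 3.

*Step 5: the derivative of $Z$.* Let $\mathcal E=\lambda\zeta+(\psi_\partial+\bar\psi I)/K$. If the rates were $c$, the derivative of $E^*\psi_x$ would be
$$E^*\bigl[\psi_{x-1}\{\mu[\mathcal Lw_1]-\lambda\dot\phi_x\,\mu[w_1]\}\bigr].$$
The last term of (5.13) gives rise to $E^*(\psi_x-\psi_{x-1})$, multiplied by a slowly varying coefficient. So summation by parts and (4.5) show that the rates $c$ would give
$$\dot Z=\lambda eZ+O(\lambda\zeta Z+\psi_\partial).$$

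To bound the effect of $c^*-c$, use (6.2) with $X=\pm\nabla\psi_x/\gamma(\rho_{x+1})$ and $a=(r+\zeta)/\bar\psi$. Then $a|X|\le C\lambda$, and the effect is at most
$$C\lambda^2(r+\zeta)Z+\frac{\bar\psi I}{r+\zeta}.$$
Recall that $K=(r+\zeta)Z$. We conclude that there is a number $e_1$ such that
$$|e_1-e|\le C\lambda r,\qquad|\dot Z/Z-\lambda e_1|\le C\mathcal E.\tag{6.8}$$

By (6.6) and (6.8), the left side of (4.9) is at most
$$\frac\lambda{r+\zeta}\Bigl\{-\Gamma+\tfrac54re_1^-+\tfrac94\zeta|e_1|\Bigr\}+C\mathcal E.$$
By (6.7) we have $\frac54re^-\le\frac34\Gamma$. So for small $\lambda$, the expression in braces is at most
$$-c(r^2+e^2)+C\lambda r^2+C\zeta(r+|e|)\le C\zeta^2.$$
This proves (4.9). ∎

## 7. Proof of Theorem 3

By translation we may assume $x=0$ and $U(0,t)=0$. For all $y$ and $z$, (3.2) and (3.3) give
$$U_0(z)\le\Phi_J(y,0)+\Phi_{[0,d]}(z-y,t).$$
Taking the infimum over $y$, and using the concavity of $f$, we get
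$$U_0(z)\le\Phi_J(z,t).\tag{7.1}$$
Hence the supremum defining $U(0,t)$ is attained within distance $Ct$ of the origin, and $|U_0(0)|\le Ct$.

The rates are bounded. So with probability at least $1-e^{-t}$, we have $|h(0,t)|\le\Delta+Ct$. We may therefore assume that $t$ is large, that $\Delta\le t$, and that $L\le t/(2C_0)$. Here $C_0$ is a large constant, which is chosen last.

Put $\ell=[t^2]$, and couple the process with the finite system by using the same Poisson clocks. The heights at the origin can differ only if $\ell/2$ consecutive bonds, on one side of the origin, ring in order before time $t$. This has probability at most $e^{-3t}$. From now on we work with the finite system.

Choose compact intervals $J_1$ and $J_2$ in $(0,d)$ on which $f''<0$, with $J\subset\operatorname{int}J_1$ and $J_1\subset\operatorname{int}J_2$. For $i=1$ or $2$, apply Section 4 with $J_i$, and put
$$M(s)=M_i(s)=\max_{|y|\le\ell}\{h(y,s)-\Phi_{J_i}(y,t-s)\}.$$
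Then $\max_y\psi_y=e^{\lambda M(s)}$. By (7.1) and the inequalities $\Phi_J\le\Phi_{J_i}\le\Phi_{[0,d]}$,
$$|M(0)|\le\Delta+C,\qquad\psi_\partial\le2e^{-c\lambda t^2}.\tag{7.2}$$
We will show that $M$ is nearly constant in time.

Let $\Omega_1$ be the event that no bond has more than $CL$ transitions in any subinterval of $[0,t]$ of length $L$. For large $C$, its probability is at least $1-e^{-5L}$. On $\Omega_1$, the oscillation of $M$ on any such interval is at most $CL$, and $M(s)\ge-Ct$ throughout.

Divide time into the intervals
$$\mathcal I_\tau=[t-2\tau,\,t-\tau],\qquad\tau=2^{-k}t\ge C_0L,\quad k\ge1.$$
A final interval of length at most $2C_0L$ remains. In each $\mathcal I_\tau$ fix a grid of at most $t$ points, with mesh at most 1, that includes the endpoints.

### 7.1 The maximum does not increase

Let $s<s'$ be grid points of $\mathcal I_\tau$. Condition on a configuration at time $s$ with $M(s)\ge-Ct$, and impose no further conditioning, so that $I=0$. Take
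$$\lambda=(L/\tau)^{1/3},\qquad\zeta=\lambda^2.$$
Conditions (4.1) and (4.4) hold if $C_0$ is large. Proposition 4.1 gives $\dot K\le C\lambda^3K+C\psi_\partial$. By (4.8), (7.2) and $L\ge\log t$,
$$E\,e^{\lambda M(s')}\le C\zeta^{-1}K(s')\le e^{CL}e^{\lambda M(s)}.$$
Hence $M(s')>M(s)+C\tau^{1/3}L^{2/3}$ has conditional probability at most $e^{-10L}$.

A union bound now gives an event $\Omega_2\subset\Omega_1$, of probability at least $1-e^{-4L}$, on which
$$M(s')\le M(s)+C\tau^{1/3}L^{2/3}\qquad\text{for all }\tau\text{ and all }s\le s'\text{ in }\mathcal I_\tau.\tag{7.3}$$
The constant in (7.3) does not depend on $C_0$. Summing over $\tau$, and adding the final interval, we obtain on $\Omega_2$
$$M(t)\le M(0)+Ct^{1/3}L^{2/3}.\tag{7.4}$$

### 7.2 The maximum does not decrease

Fix $\tau$ and put $t_0=t-2\tau$. Condition on a configuration at time $t_0$ with $M(t_0)\ge-Ct$. For large constants $C_1$ and $C_2$, let
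$$u=C_1\tau^{1/3}L^{2/3},\qquad N=\lceil C_2\log t\rceil.$$
Suppose that $\Omega_2$ occurs and that $M(t-\tau)\le M(t_0)-Nu$. Let $t_k$ be the first grid time at which $M\le M(t_0)-ku$. By (7.3) and the oscillation bound, these times are strictly increasing, and
$$|M(s)-M(t_0)+ku|\le2u\qquad\text{for }s\in[t_k,t_{k+1}],\ 0\le k<N.\tag{7.5}$$

Now fix one of the at most $t^N\le e^{NL}$ possible sequences $(t_k)$. Let $A$ be the event that (7.5) holds with $3u$ in place of $2u$, and with $\Phi_{J_i}$ frozen between consecutive grid times. Freezing changes $M$ by at most a constant. So $A$ contains the event (7.5), and it implies (7.5) with $4u$ in place of $2u$. It has the form (4.2), with the grid as the partition.

If $P(A)>0$, apply Proposition 4.1 to $P^*=P(\cdot\mid A)$ with
$$\lambda=1/u,\qquad\zeta=u/\tau.$$
Then $\lambda\zeta=1/\tau$, and (4.1) holds if $C_0$ is large in terms of $C_1$. Moreover
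$$\lambda\zeta^{-1/2}=C_1^{-3/2}L^{-1}.$$
On $A$, the value of $\max_y\psi_y$ is determined within a factor $e^8$. By (7.2), also $\psi_\partial\le e^{-ct}\bar\psi$. Thus (4.10) gives
$$\bar\psi\le CC_1^{-3/2}L^{-1}K.$$

Integrate the second bound in (4.9) from $t_0$ to $t_N$. Using (4.3) and (4.8), we find
$$\frac14\log\frac{Z(t_0)}{Z(t_N)}\le C\log t+CC_1^{-3/2}L^{-1}\log\frac1{P(A)}.$$
The definition of $A$ shows that the left side is at least $N/4-C\log t$. The constants $C$ here do not depend on $C_1$ or $C_2$. So we can choose $C_1$ and $C_2$ so that $P(A)\le e^{-5NL}$.

Sum over the sequences $(t_k)$, and then over $\tau$. We conclude that, with probability at least $1-e^{-3L}$,
$$M(t)\ge M(0)-Ct^{1/3}L^{2/3}\log t.\tag{7.6}$$

### 7.3 Conclusion

Since $h(0,t)\le M_1(t)$, the upper bound in (3.4) follows from (7.2) and (7.4).

Let $\Delta'=C(\Delta+t^{1/3}L^{2/3}\log t)$, and let $y$ attain the maximum in $M_2(t)$. By (7.6) for $J_2$ and (7.4) for $J_1$,
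$$\Phi_{J_2}(y,0)-\Delta'\le h(y,t)\le\Phi_{J_1}(y,0)+\Delta'.$$
As $\Phi_{J_2}(y,0)-\Phi_{J_1}(y,0)\ge c|y|$, this forces $|y|\le C\Delta'$. The height is Lipschitz in space, so $h(0,t)\ge-C\Delta'$. The exceptional probabilities add up to less than $e^{-L}$. ∎

## 8. Proof of Theorems 1 and 2

Let $h$ be the height of $\eta^n$, normalized by $h(0,0)=0$, and put $\tilde h(y)=h(y,0)-\rho y$. Fix $x$ and $t$, and set
$$T=n^\nu t,\qquad X=[nx]+[f'(\rho)T].$$
Let $J$ be a small compact interval with $\rho$ in its interior.

Define $U_0$ by interpolating $h(\cdot,0)$ linearly on a mesh of size $\lceil\log^2n\rceil$ that covers $\{|y-X|\le T^2\}$. Extend it with slope $\rho$. By Hoeffding's inequality, all its slopes lie in $J$, except on an event whose probability is summable in $n$.

Apply Theorem 3 conditionally on the initial configuration, with $\Delta=C\log^2n$ and $L=3\log T$. Almost surely,
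$$h(X,T)=U(X,T)+O(T^{1/3}\log^2n).\tag{8.1}$$

Put $\tilde U_0(y)=U_0(y)-\rho y$ and
$$\Lambda(p)=\max_{0\le u\le d}\bigl\{(u-\rho)p+f(u)-f(\rho)-f'(\rho)(u-\rho)\bigr\}.$$
This function is convex. Near $0$ it equals $p^2/(2|f''(\rho)|)+O(|p|^3)$, so $\Lambda(p)\ge c\min(p^2,|p|)$. Formula (3.2) becomes
$$U(X,T)-\rho X+Tf(\rho)=\sup_y\bigl\{\tilde U_0(nx+y)-T\Lambda(y/T)\bigr\}+O(1).\tag{8.2}$$
Since $\tilde U_0$ is constant on each side of the interpolation range, only points of that range matter. There, Hoeffding's inequality shows that almost surely, for large $n$,
$$\Bigl|\tilde U_0(nx+y)-\tilde h([nx])-n^{1-\beta}\bigl(V_0(x+y/n)-V_0(x)\bigr)\Bigr|\le|y|^{1/2}\log n+C\log^2n.\tag{8.3}$$

It follows that the supremum in (8.2) is attained at a point with
$$|y|\le C(Tn^{-\beta}+T^{2/3}\log n),\tag{8.4}$$
and that it equals
$$\tilde h([nx])+O(Tn^{-2\beta}+T^{1/3}\log^2n).$$
Combine this with (8.1), and subtract the resulting formulas for two values of $x$. This proves Theorem 1.

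Now let $\nu=1+\beta$ with $\beta<1/2$. Then (8.4) gives $|y|\le Cn$, and
$$T^{1/3}\log^2n+n^{1/2}\log n=o(n^{1-\beta}).$$
Also $\tilde h([nx])=n^{1-\beta}V_0(x)+o(n^{1-\beta})$ almost surely. Uniformly for $|y|\le Cn$,
$$n^{\beta-1}\,T\Lambda(y/T)=\frac{(y/n)^2}{2|f''(\rho)|t}+o(1).$$
Hence (8.1)–(8.3) and (2.4) give
$$n^{\beta-1}\bigl\{h(X,T)-\rho X+Tf(\rho)\bigr\}\longrightarrow V(x,t)\qquad\text{almost surely.}$$
Subtracting these limits for two values of $x$ proves Theorem 2. ∎
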